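\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\one}{\mathbf 1}
\newcommand{\load}{\operatorname{load}}

\begin{document}

\title{Granular Local Search -- a Route to Hyperfiniteness for Borel Graphs of Intermediate Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Borel graphs whose balls grow subexponentially. Greb\'ik, Marks, Rozho\v{n} and Shinko \cite{GMRS} proved that growth $\exp(O(r^\alpha))$ implies hyperfiniteness for $\alpha$ up to about $0.1523$, and posed the problem of raising this exponent. An announced result of Yu gives about $0.1716$. We prove hyperfiniteness for every $\alpha<1/2$, and more generally for growth $\exp(O(\sqrt r/(\log r)^c))$ with $c>3/2$. The result extends to pointwise growth bounds and to increasing unions. The proof adapts the Lyapunov method behind granular DeGroot dynamics \cite{AAAP}, and produces infinitely many bounded partitions that together cut each edge a bounded number of times. We show that this stronger conclusion fails for every $\alpha>2/3$.
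\end{abstract}

\section{Introduction}

Many equivalence relations in dynamics are best understood through finite approximations. A Borel equivalence relation is \emph{hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes. Weiss \cite{Weiss} asked in 1984 whether the orbit relation of every Borel action of a countable amenable group is hyperfinite. The answer is positive if a null set may be discarded \cite{OW}. The Borel question allows no exceptional points, and it remains open.

A geometric counterpart of the question replaces the group by a bound on the size of balls. Conley et al.\ \cite[p.~879]{CJMST20} record the problem of whether every Borel graph of uniformly subexponential growth is hyperfinite. Bernshteyn and Yu \cite{BY} settled the case of polynomial growth. Greb\'ik et al.\ \cite{GMRS} reached growth $\exp(O(r^\alpha))$, where $\alpha\approx0.1523$ solves $(1-\alpha)^3=4\alpha$. They report that an announced estimate of Yu improves this to $3-2\sqrt2\approx0.1716$. They also show that their hyperfiniteness criterion is the best their method can give, and they single out the increase of $\alpha$ as an open problem.

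We solve this problem by raising the exponent to every $\alpha<1/2$. Our tool comes from social learning. Amir et al.\ \cite{AAAP} consider agents whose opinions are granular, so that each revision lowers a local energy by a definite amount. Such a revision also lowers the energy discounted by the distance from an observer, wherever the observer stands. Under subexponential growth the discounted energy is finite, and its value bounds what can ever happen at the observer's location. This turns an estimate on an average into an estimate at \emph{every} point, which is what a Borel construction requires.

Our first main result, Theorem~\ref{thm:main}, says that if balls of radius $r$ have somewhat fewer than $e^{\sqrt r}$ points, then there are infinitely many Borel partitions into bounded sets such that each edge is cut by boundedly many of them. Hyperfiniteness follows at once. Our second main result, Theorem~\ref{thm:union}, allows pointwise growth bounds and increasing unions, and so contains \cite[Theorem A]{GMRS}.

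We do not settle the question for all subexponential growth rates. Our third result, Theorem~\ref{thm:barrier}, identifies an obstacle: above the exponent $2/3$, partitions with a bounded number of cuts per edge need not exist, even with no measurability requirement.

The positive results follow from three statements that hold under any subexponential growth bound. These are formulated in Section~\ref{sec:framework}, combined in Section~\ref{sec:fit}, and proved in Appendices~\ref{app:stable}--\ref{app:thin}. Theorem~\ref{thm:barrier} is proved in Section~\ref{sec:barrier}.

\subsection{Related literature}

Weiss's question has a positive answer for groups of polynomial growth \cite{JKL}, abelian groups \cite{GJ}, locally nilpotent groups \cite{SS} and polycyclic groups \cite{CJMST23}. The work closest to ours is \cite{GMRS}. We share with it a plan due to Gao and Jackson \cite{GJ}: each new boundary is adjusted at smaller and smaller scales so that it avoids the earlier ones. Our adjustment is different. We choose it by minimizing a weighted volume, which lets consecutive scales differ by a factor of only two.

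Spatially discounted energies were used for majority dynamics by Ginosar and Holzman \cite{GH} and by Tamuz and Tessler \cite{TT}. Conley and Tamuz \cite{CT} brought them into Borel combinatorics to construct unfriendly colorings under subexponential growth. Theorem~\ref{thm:stable} is their argument combined with a status quo bias in the spirit of \cite{AAAP}. From \cite{AAAP} we also take the quantitative use of the Lyapunov function, which drives Theorem~\ref{thm:thin}.

Several ingredients come from the theory of algorithms. These are ball carving \cite{AP,LS}, which is also used in \cite{BY,GMRS}, multiplicative weights \cite{AHK}, and refinement through many scales with summable losses, as in the packet routing theorem of \cite{LMR}. For growth $\exp(O(r^\alpha))$, the bound in Theorem~\ref{thm:cover} is the one announced by Yu, whose proof is reported in \cite{GMRS} to use the Lov\'asz Local Lemma. We claim no priority for that bound and prove it by local search. Finally, Section~\ref{sec:barrier} uses the Gaussian rotation argument of \cite{KKO} and is inspired by the spherical cubes of \cite{KORW}.

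\section{Setting and Preliminaries}

A \emph{space} is a nonempty standard Borel space $X$ with a Borel metric $d$ that may take the value $\infty$. The main example is a locally finite Borel graph with its path metric. We write $B(x,r)$ for the closed ball, and set
\[
V(r):=\sup_{x\in X}|B(x,r)|,\qquad E_d:=\{(x,y):d(x,y)<\infty\}.
\]
The space has \emph{subexponential growth} if $V(r)<\infty$ for all $r$ and $\log V(r)=o(r)$. It is \emph{$c$-slow} if $\log V(r)=O(\sqrt r/(\log r)^c)$ as $r\to\infty$. Growth $\exp(O(r^\alpha))$ with $\alpha<1/2$ is $c$-slow for every $c$.

We use two standard facts. First, by the Lusin--Novikov theorem \cite[Theorem 18.10]{Kechris}, the points of countable balls can be enumerated in a Borel way. Hence counting, summing and quantifying over such balls preserve Borel measurability, and we do so without comment. Second, the vertices of a Borel graph of bounded degree can be partitioned into finitely many Borel independent sets \cite[Proposition 4.6]{KST}.

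A \emph{bounded partition} is an equivalence relation on $X$ whose classes have uniformly bounded diameter. For a sequence $P_0,P_1,\ldots$ of bounded partitions, where the diameter bound may depend on the index, let
\[
\load(x,y):=|\{l:(x,y)\notin P_l\}|.
\]

\begin{lemma}\label{lem:load}
Suppose that all balls are finite. If some sequence of Borel bounded partitions has $\load(x,y)<\infty$ for all $(x,y)\in E_d$, then $E_d$ is hyperfinite.
\end{lemma}

\begin{proof}
The Borel equivalence relations $\bigcap_{l\ge k}P_l$ have finite classes, increase with $k$, and have union $E_d$.
\end{proof}

Growth enters our estimates through the function
\[
H(\gamma):=\sup_{r\ge0}\,\bigl(\log V(r)-\gamma r\bigr),\qquad \gamma>0.
\]
It is non-negative, and it is finite under subexponential growth.

\begin{lemma}\label{lem:H}
If the space is $c$-slow with $c>0$, then there is a constant $C$ such that $H(\gamma)\le C\gamma^{-1}(\log(1/\gamma))^{-2c}$ for all $\gamma\in(0,1/2]$.
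\end{lemma}

\begin{proof}
Choose $C'>0$ with $\log V(r)\le C'\sqrt r/(\log r)^c$ for $r\ge2$, and put $a=C'/(\log(1/\gamma))^c$. For $r\ge1/\gamma$ we have $\log V(r)-\gamma r\le a\sqrt r-\gamma r\le a^2/(4\gamma)$. For $r\le1/\gamma$ we have $\log V(r)\le\log V(1/\gamma)\le a/\sqrt\gamma$. This is $O(a^2/\gamma)$ because $\sqrt\gamma=O(a)$.
\end{proof}

\section{Main Results}

We begin with a single space and a uniform growth bound.

\begin{theorem}\label{thm:main}
Let $(X,d)$ be $c$-slow for some $c>3/2$. There are Borel bounded partitions $P_0,P_1,\ldots$ and a constant $C$ such that
\[
\load(x,y)\le C\,(1+d(x,y))\qquad\text{for all }(x,y)\in E_d.
\]
In particular, $E_d$ is hyperfinite.
\end{theorem}

We next pass to families of metrics and drop the uniformity.

\begin{theorem}\label{thm:union}
Let $c>3/2$, and let $d_0\ge d_1\ge\cdots$ be Borel metrics on $X$, possibly taking the value $\infty$. Suppose that for every $n$ and $x$,
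\[
\log|B_{d_n}(x,r)|=O\bigl(\sqrt r/(\log r)^c\bigr),
\]
with a constant that may depend on $n$ and $x$. Then $\bigcup_nE_{d_n}$ is hyperfinite.
\end{theorem}

For example, an increasing union of Borel graphs with growth exponents $\alpha_n<1/2$ is hyperfinite. So is any Borel action, free or not, of a countable group whose finitely generated subgroups have orbital Schreier graphs obeying this bound.

The load bound of Theorem~\ref{thm:main} does not extend to all subexponential growth rates.

\begin{theorem}\label{thm:barrier}
For every $\alpha\in(2/3,1)$ there is a countable graph of bounded degree with $\log V(r)=O(r^\alpha)$ in which every infinite sequence of bounded partitions has unbounded load on the edges.
\end{theorem}

\section{Outline of the Technical Contribution}

Under subexponential growth it is not hard to find a partition that cuts few edges on average. The difficulty is that a sequence of such partitions may return infinitely often to the same edge. We therefore keep each cut in the form of a thick wall, and narrow the wall gradually while steering it away from points that earlier walls have covered often. There are four steps.

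\begin{enumerate}[{Step} 1.]
\item A local search that accepts only gains above a fixed threshold converges at every point. Its limit is Borel and nearly optimal in all balls up to a prescribed radius.
\item At each scale $s$, repeated local search covers $X$ by about $H(1/s)$ sets, each made of bounded pieces more than $s$ apart. We surround each set by a wall of thickness comparable to $s$.
\item Walls of thickness $2s$, presented one at a time, can be narrowed to thickness $s$. This halves the number of walls through each point, up to a small relative error and an additive error of about $H(1/s)$.
\item We pass each wall through all smaller dyadic scales and add up the errors.
\end{enumerate}

Step 3 is the main one. A wall of thickness $2s$ contains two disjoint walls of thickness $s$. Given any weights and any ball, one of the two carries at most half of the original wall's weight in that ball. Different balls prefer different choices, but a locally optimal wall competes with all these choices at once, at the price of a shell around each ball. After discounting by distance, the shells contribute only a small relative error. If the weights are updated multiplicatively, their discounted sum is then an almost non-increasing Lyapunov function for every observer. Its initial value bounds the weight at the observer forever.

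Step 4 explains the exponent. An error made at scale $s$ is divided by about $s$ on the way down to scale $1$. For growth $\exp(r^\alpha)$ the error $H(1/s)$ has order $s^{\alpha/(1-\alpha)}$. The sum of $H(1/s)/s$ over dyadic $s$ therefore converges exactly when $\alpha<1/2$.

\section{General Framework}\label{sec:framework}

In this section and in the appendices, $(X,d)$ is any space of subexponential growth.

\subsection{List of notations}

\begin{itemize}
\item An \emph{$s$-chain} is a finite sequence of points with consecutive distances at most $s$. The \emph{$s$-components} of $T\subseteq X$ are the classes of points joined by $s$-chains inside $T$.
\item An \emph{$s$-separator} is a pair $A=(A^+,A^-)$ of Borel sets with $d(x,y)>s$ for all $x\in A^+$ and $y\in A^-$. Its \emph{wall} is $Z(A):=X\setminus(A^+\cup A^-)$.
\item A separator $\hat A$ \emph{extends} $A$ if $\hat A^+\supseteq A^+$ and $\hat A^-\supseteq A^-$. In that case $Z(\hat A)\subseteq Z(A)$.
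\item A \emph{local cost problem} consists of a finite set $S$ of opinions, a bounded Borel cost $\phi\colon X\times S\to[0,\infty)$, a range $t\ge0$, and a Borel rule that specifies for each $x$ which maps $B(x,t)\to S$ are allowed.
\item A \emph{profile} is a map $\sigma\colon X\to S$. It is \emph{admissible} if for every $x$ its restriction to $B(x,t)$ is allowed.
\item An \emph{$r$-move at $x$} replaces an admissible $\sigma$ by an admissible $\sigma'$ that agrees with it outside $B(x,r)$. The \emph{gain} of the move is
\[
\sum_{y\in B(x,r)}\bigl(\phi(y,\sigma(y))-\phi(y,\sigma'(y))\bigr).
\]
\end{itemize}

\subsection{Generalized results}

\begin{definition}
An admissible profile is \emph{$(r,\eta)$-stable} if no $r$-move has gain greater than $\eta$.
\end{definition}

\begin{theorem}\label{thm:stable}
If a local cost problem has an admissible Borel profile, then it has an $(r,\eta)$-stable Borel profile for all $r,\eta>0$.
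\end{theorem}

The proof is in Appendix~\ref{app:stable}. The next theorem supplies the sets that our walls will surround. It is proved in Appendix~\ref{app:cover}.

\begin{theorem}\label{thm:cover}
Let $s>0$ and $m=m(s):=\lfloor5H(1/(5s))\rfloor+1$. Then $X$ is a union of $m$ Borel sets, all of whose $s$-components have diameter at most $2ms$.
\end{theorem}

The third theorem narrows a sequence of walls. It is proved in Appendix~\ref{app:thin}.

\begin{theorem}\label{thm:thin}
Let $s>0$ and $\delta\in(0,1/4]$, and put
\[
Q(s,\delta):=\frac1\delta\Bigl(H\Bigl(\frac{\delta}{4s}\Bigr)+\log\frac9\delta\Bigr).
\]
There is a procedure that receives $2s$-separators $A_1,A_2,\ldots$ and returns $s$-separators $\hat A_1,\hat A_2,\ldots$ with the following properties.
\begin{enumerate}[(i)]
\item $\hat A_n$ extends $A_n$ and depends only on $A_1,\ldots,A_n$.
\item For every $x\in X$ and every $N$,
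\[
|\{n\le N:x\in Z(\hat A_n)\}|\le\bigl(\tfrac12+2\delta\bigr)\,|\{n\le N:x\in Z(A_n)\}|+Q(s,\delta).
\]
\end{enumerate}
\end{theorem}

Our construction has no largest scale from which to start. Property (i) is what makes it a well-defined recursion.

\section{From the General Framework to the Main Results}\label{sec:fit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $p$ with $1<p<c-\frac12$. For $j\ge0$ put
\[
\delta_j:=\tfrac14(j+1)^{-p},\qquad m_j:=m(3\cdot2^j),\qquad Q_j:=Q(2^j,\delta_j).
\]
By Lemma~\ref{lem:H}, $2^{-j}m_j=O((j+1)^{-2c})$ and $2^{-j}Q_j=O((j+1)^{2p-2c})$. Since $p>1$ and $2c-2p>1$,
\begin{equation}\label{eq:C0}
C_0:=\prod_{j\ge0}(1+4\delta_j)\cdot\sum_{j\ge0}2^{-j}(m_j+Q_j)<\infty.
\end{equation}

\emph{The separators.} For each $l\ge0$, apply Theorem~\ref{thm:cover} with $s=3\cdot2^l$, and call the resulting $m_l$ sets the sets of \emph{level} $l$. List all these sets as $T_1,T_2,\ldots$ in order of non-decreasing level, and let $l(n)$ be the level of $T_n$. Define the $2^{l(n)}$-separator
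\[
A_{n,l(n)}:=\bigl(T_n,\ \{y:d(y,T_n)>2^{l(n)}\}\bigr).
\]
For each $j\ge0$ we run one copy of the procedure of Theorem~\ref{thm:thin}, with parameters $(2^j,\delta_j)$. We treat $n=1,2,\ldots$ in turn. For $j=l(n)-1,\ldots,0$, we give $A_{n,j+1}$ to copy $j$ as its next input and call the output $A_{n,j}$. Each stage $n$ consists of finitely many steps. Thus $A_{n,j}$ is a well-defined $2^j$-separator for $0\le j\le l(n)$.

\emph{Counting walls.} Fix $x$ and $N$, and let
\[
a_j:=|\{n\le N: l(n)\ge j,\ x\in Z(A_{n,j})\}|.
\]
There are $m_j$ indices of level $j$, and every index of higher level has passed through copy $j$. By Theorem~\ref{thm:thin}, $a_j\le m_j+Q_j+(\frac12+2\delta_j)a_{j+1}$. Equivalently,
\[
2^{-j}a_j\le2^{-j}(m_j+Q_j)+(1+4\delta_j)\,2^{-(j+1)}a_{j+1}.
\]
Since $a_j=0$ for $j>l(N)$, iteration and \eqref{eq:C0} give $a_j\le C_02^j$. Letting $N\to\infty$, we obtain
\begin{equation}\label{eq:walls}
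|\{n:l(n)\ge j,\ x\in Z(A_{n,j})\}|\le C_02^j\qquad\text{for all }x\text{ and }j.
\end{equation}

\emph{The partitions.} Let $U_n:=A_{n,0}^+$, and write $l=l(n)$. Since $A_{n,0}$ extends $A_{n,l}$,
\[
T_n\subseteq U_n\subseteq\{y:d(y,T_n)\le2^l\}.
\]
Replacing each point of a $2^l$-chain in $U_n$ by a nearest point of $T_n$ gives a $3\cdot2^l$-chain in $T_n$. Hence the $2^l$-components of $U_n$ have diameter at most $(6m_l+2)2^l$.

The sets $U_n$ of level $l$ cover $X$. Let $n_l(x)$ be the first index $n$ of level $l$ with $x\in U_n$. Put $(x,y)\in P_l$ if $n_l(x)=n_l(y)$ and $x,y$ lie in the same $2^l$-component of $U_{n_l(x)}$. This is a Borel bounded partition.

Let $(x,y)\in E_d$, and let $j\ge0$ be least with $d(x,y)\le2^j$. Suppose that $l\ge j$ and $(x,y)\notin P_l$. Then some $U_n$ of level $l$ contains exactly one of $x,y$. For this $n$, one of the two points lies in $Z(A_{n,j})$. Otherwise they would lie on the same side of the $2^j$-separator $A_{n,j}$, and hence on the same side of $A_{n,0}$. By \eqref{eq:walls},
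\[
\load(x,y)\le j+2C_02^j=O(1+d(x,y)).
\]
Hyperfiniteness follows from Lemma~\ref{lem:load}.
\end{proof}

As in \cite{GMRS}, pointwise bounds are handled by a change of metric. Here a single new metric also absorbs the union.

\begin{proof}[Proof of Theorem~\ref{thm:union}]
For integers $n\ge0$ and $k\ge1$, let $X_{n,k}$ be the Borel set of all $x$ such that
\[
\log|B_{d_n}(x,r)|\le k\sqrt r/(\log r)^c\qquad\text{for all integers }r\ge2.
\]
For fixed $n$, each point lies in $X_{n,k}$ for all large $k$. Join distinct $x,y\in X_{n,k}$ with $d_n(x,y)\le k$ by a \emph{link of type $(n,k)$}, and give this link length $n+e^{e^k}$. Let $d$ be the resulting path metric. It is Borel, and $E_d=\bigcup_nE_{d_n}$. Only finitely many types have length below a given bound, so finite distances are attained by paths.

Fix $x$ and $r$ with $B_d(x,r)\neq\{x\}$. Among the links that lie on paths from $x$ of length at most $r$, choose one whose type $(n,k)$ has maximal $n$. Let $z\in X_{n,k}$ be one of its endpoints. The length of every link on these paths is at least the $d_n$-distance between its endpoints. Therefore $B_d(x,r)\subseteq B_{d_n}(z,\lceil2r\rceil)$. Since $k\le\log\log r$,
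\[
\log|B_d(x,r)|=O\Bigl(\frac{\sqrt r\,\log\log r}{(\log r)^c}\Bigr)
\]
uniformly in $x$. Thus $(X,d)$ is $c'$-slow for any $c'\in(3/2,c)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Unbounded load above the exponent 2/3}\label{sec:barrier}

We prove Theorem~\ref{thm:barrier} by constructing graphs of degree at most six in which $D$ partitions force a load of almost $\sqrt D$, and then subdividing their edges. We use two known results.

\begin{itemize}
\item For every large $n$ there is a $4$-regular graph on $n$ vertices with second adjacency eigenvalue at most $7/2$ \cite{Alon}. In such a graph at least $\frac14\min\{|F|,n-|F|\}$ edges leave each vertex set $F$.
\item The Poincar\'e--Miranda theorem \cite{Kulpa}: a continuous map $f\colon[-T,T]^D\to\mathbb R^D$ has a zero if, for each $i$, $f_i\le0$ on the face $z_i=-T$ and $f_i\ge0$ on the face $z_i=T$.
\end{itemize}

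Let $D$ be a large integer, $k:=\lceil\sqrt D\log D\rceil$, and $K:=\{v\in\mathbb Z^D:\|v\|_\infty\le D\}$. Let $\xi$ be a standard Gaussian vector in $\mathbb R^D$, and put $p(v):=\Pr(\lfloor k\xi\rfloor=v)$, where rounding is coordinatewise. Let $\Omega$ be a finite set with a map $\nu\colon\Omega\to K$ such that
\[
|\nu^{-1}(v)|=\bigl\lceil|K|\,(p(v)+p(-v))\bigr\rceil\qquad(v\in K).
\]
Then $|K|\le|\Omega|\le3|K|$, and so
\begin{equation}\label{eq:dom}
p(\pm v)\le3|\nu^{-1}(v)|/|\Omega|\qquad(v\in K).
\end{equation}
Place an expander as above on $\Omega$. The graph $\Gamma_D$ has vertex set $\mathbb Z^D\times\Omega$. It joins $(u,b)$ to $(u,b')$ when $bb'$ is an edge of the expander, and to $(u+\nu(b),b)$ when $\nu(b)\ne0$. Its degree is at most six.

\begin{lemma}\label{lem:gauss}
There is an absolute constant $c_0>0$ such that the following holds for all large $D$. Let $h\colon\mathbb Z^D\times\Omega\to\{0,1\}^D$. Suppose that for some $R$ and all $i$, $h_i(u,b)=1$ when $u_i\ge R$ and $h_i(u,b)=0$ when $u_i\le-R$. Then $\|h(x)-h(y)\|_1\ge c_0\sqrt D/\log D$ for some edge $xy$ of $\Gamma_D$.
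\end{lemma}

\begin{proof}
Let $L$ be the maximum of $\|h(x)-h(y)\|_1$ over the edges, and let $\bar h(u)$ be the average of $h(u,b)$ over $b\in\Omega$. The expander has $2|\Omega|$ edges. Applying its expansion to each coordinate gives
\begin{equation}\label{eq:exp}
\frac1{|\Omega|}\sum_b\|h(u,b)-\bar h(u)\|_1\le2\sum_i\min\{\bar h_i(u),1-\bar h_i(u)\}\le16L.
\end{equation}
For $v\in K$, let $g(u,v)$ be the average of $\|h(u,b)-\bar h(u)\|_1$ over $b\in\nu^{-1}(v)$. By the triangle inequality, and by \eqref{eq:dom} and \eqref{eq:exp},
\begin{gather}
\|\bar h(u)-\bar h(u+v)\|_1\le g(u,v)+L+g(u+v,v),\label{eq:tri}\\
\sum_{v\in K}p(\pm v)\,g(u,v)\le48L.\label{eq:avg}
\end{gather}

Put $\theta:=\pi/(2k)$ and $\tau:=k/\sin\theta$. Let $\xi'$ be an independent copy of $\xi$. For $z\in\mathbb R^D$ and $t=0,\ldots,k$, define
\[
Y_t:=z+\tau\bigl(\xi\cos(t\theta)+\xi'\sin(t\theta)\bigr),\qquad U_t:=\lfloor Y_t\rfloor.
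\]
The pairs $(Y_t,Y_{t+1})$ have a common law, which is symmetric under exchanging the two entries. Also, $Y_0$ and $Y_k$ are independent. The vector $\mathbb E\bar h(U_0)$ is continuous in $z$. Its $i$th coordinate tends to $1$ as $z_i\to\infty$ and to $0$ as $z_i\to-\infty$, uniformly in the other coordinates. By the Poincar\'e--Miranda theorem we may fix $z$ so that $\mathbb E\bar h_i(U_0)=\frac12$ for all $i$.

We have $U_1-U_0=\lfloor k(a+\xi')\rfloor$, where
\[
a:=(Y_0-U_0)/k-\xi\tan(\theta/2)
\]
is a function of $\xi$. Since $\tan(\theta/2)\le1/k$, the inequality $\|\xi\|_2\le2\sqrt D$ implies $\|a\|_2\le3/\log D$. Let
\[
\mathcal E:=\{\|\xi\|_2\le2\sqrt D,\ \ \langle a,\xi'\rangle\le1,\ \ \|\xi'\|_\infty\le\log D\}.
\]
Chebyshev's inequality and the Gaussian tail bound give
\[
\Pr(\mathcal E^c)\le\frac2{9D}+e^{-(\log D)^2/18}+2De^{-(\log D)^2/2}=O(1/D).
\]
For large $D$ we have $U_1-U_0\in K$ on $\mathcal E$. Given $\xi$, the density of $a+\xi'$ relative to the standard Gaussian law, evaluated at $a+\xi'$, is $\exp(\langle a,\xi'\rangle+\|a\|_2^2/2)$. On $\mathcal E$ this is at most $e^2$. Hence
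\[
\Pr(\mathcal E,\ U_1-U_0=v\mid Y_0)\le e^2p(v).
\]
By symmetry, there is an event $\mathcal E'$ with $\Pr(\mathcal E')=\Pr(\mathcal E)$ and
\[
\Pr(\mathcal E',\ U_1-U_0=v\mid Y_1)\le e^2p(-v).
\]
We use \eqref{eq:tri} and \eqref{eq:avg} on $\mathcal E\cap\mathcal E'$, and the trivial bound $D$ elsewhere. This gives
\[
\mathbb E\|\bar h(U_0)-\bar h(U_1)\|_1\le(96e^2+1)L+O(1).
\]
Summing over the $k$ steps, $\mathbb E\|\bar h(U_0)-\bar h(U_k)\|_1=O(k(L+1))$.

Finally, let $b,b'$ be uniform in $\Omega$, independent of each other and of $\xi,\xi'$. For each $i$, $h_i(U_0,b)$ and $h_i(U_k,b')$ are independent fair bits. By \eqref{eq:exp},
\[
D/2=\mathbb E\|h(U_0,b)-h(U_k,b')\|_1\le32L+O(k(L+1)).
\]
Since $D/k\sim\sqrt D/\log D$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Choose $\lambda\in(0,1/2)$ such that $\beta:=1/(1+\lambda)<\alpha$. Obtain $G_D$ from $\Gamma_D$ by replacing each edge with a path of $\rho:=\lceil D^\lambda\rceil$ edges. Our graph is the disjoint union of the $G_D$ over all large $D$.

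Consider a ball of radius $r\ge1$ in $G_D$. If $r<\rho/2$, it contains at most one vertex of $\Gamma_D$ and so has $O(r)$ points. Suppose that $r\ge\rho/2$, and put $t:=3r/\rho$. The ball then has at most $6\rho$ times as many points as some ball of radius $t$ in $\Gamma_D$. The latter has size at most
\[
\min\bigl\{6^{t+1},\ 3(2D+1)^D(2Dt+1)^D\bigr\}.
\]
Since $D\le(2r)^{1/\lambda}$, the logarithm of this minimum is at most a constant times
\[
\min\{r/\rho,D\}\log(2r)\le(r/\rho)^\beta D^{1-\beta}\log(2r)\le r^\beta\log(2r).
\]
Therefore $\log V(r)=O(r^\alpha)$.

Now let $P_0,P_1,\ldots$ be bounded partitions, and fix $D$. For a vertex $x$ of $\Gamma_D$ and $1\le i\le D$, set $h_i(x)=1$ if the $P_i$-class of $x$ contains a vertex $(u,b)$ with $u_i\ge0$, and $h_i(x)=0$ otherwise. The partitions are bounded, so $h$ satisfies the hypothesis of Lemma~\ref{lem:gauss}. Hence the endpoints of some edge of $\Gamma_D$ are separated by at least $c_0\sqrt D/\log D$ partitions. Some edge of the corresponding path in $G_D$ has load at least $c_0\sqrt D/(\rho\log D)$, which tends to infinity with $D$.
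\end{proof}

\section{Discussion}

Our growth condition falls short of $e^{\sqrt r}$ by a logarithmic factor in the exponent. The same threshold appears in Grigorchuk's gap conjecture \cite{Grig}, which predicts that finitely generated groups of slower growth have polynomial growth. Theorem~\ref{thm:union} gives hyperfiniteness for groups in nearly all of this range without assuming the conjecture. If the conjecture is true, its new cases are Borel graphs and non-free actions. The theorem does not reach free actions of the first Grigorchuk group, whose growth exponent is about $0.7674$ \cite{EZ}.

Theorems~\ref{thm:main} and \ref{thm:barrier} place the critical exponent for bounded load in the interval $[1/2,2/3]$. We do not know its value. The graphs of Theorem~\ref{thm:barrier} are countable and hence hyperfinite, so they leave the question of \cite{CJMST20} open. They do show that a positive answer obtained through Lemma~\ref{lem:load} must allow loads that are finite on each edge but unbounded over the graph.

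\appendix

\section{Proof of Theorem~\ref{thm:stable}}\label{app:stable}

Let $W$ be an upper bound for $\phi$. The graph that joins distinct points at distance at most $2r+2t$ has bounded degree. Hence $X$ has a finite Borel partition in which distinct points of the same part are more than $2r+2t$ apart.

Start from an admissible Borel profile $\sigma_0$ and activate the parts in cyclic order. At each time, every active point that has an $r$-move of gain greater than $\eta$ makes the first such move. Here moves are ordered lexicographically, using a Borel linear order on $X$ and an order on $S$. The other active points keep the status quo.

The balls changed at a given time are disjoint, and each ball of radius $t$ meets at most one of them. Thus all the resulting profiles $\sigma_n$ are admissible. The moves available at $x$ depend only on the profile on $B(x,r+2t)$, so each $\sigma_n$ is Borel.

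Choose $\gamma>0$ with $(e^{\gamma r}-1)WV(r)\le\eta/2$. For an observer $o\in X$, define
\[
L_o(n):=\sum_{y:\,d(o,y)<\infty}e^{-\gamma d(o,y)}\phi(y,\sigma_n(y)).
\]
The series converges, since it is at most $W\sum_{i\ge0}V(i+1)e^{-\gamma i}$. If $d(o,x)<\infty$ and $y\in B(x,r)$, then
\[
|e^{-\gamma d(o,y)}-e^{-\gamma d(o,x)}|\le(e^{\gamma r}-1)e^{-\gamma d(o,x)}.
\]
A move made at $x$ therefore lowers $L_o$ by at least
\[
e^{-\gamma d(o,x)}\bigl(\eta-(e^{\gamma r}-1)WV(r)\bigr)\ge\tfrac\eta2e^{-\gamma d(o,x)}.
\]
The effects of simultaneous moves add up, by absolute convergence. It follows that $L_o$ is non-increasing and that at most $2L_o(0)/\eta$ moves are made at $o$.

This holds for every $o$, and balls are finite. Hence each opinion changes finitely often. The pointwise limit $\sigma$ is Borel and admissible. Suppose that $\sigma$ had an $r$-move at $x$ of gain greater than $\eta$. The same move would be available from the time the profile on $B(x,r+2t)$ has stabilized. The point $x$ would then change this profile at its next activation, a contradiction. \qed

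\section{Proof of Theorem~\ref{thm:cover}}\label{app:cover}

By the definitions of $H$ and $m$,
\begin{equation}\label{eq:m}
\log V(ms)\le H(1/(5s))+m/5<2m/5<m\log(3/2).
\end{equation}
Call a set \emph{scattered} if its $s$-components have diameter at most $2ms$. We start with the usual ball carving argument.

\begin{lemma}\label{lem:carve}
Every finite set $F\subseteq X$ has a scattered subset of size at least $|F|/2$.
\end{lemma}

\begin{proof}
Pick $y\in F$. Since $V(ms)<2^m$, there is an integer $0\le i<m$ with
\[
|F\cap B(y,(i+1)s)|\le2|F\cap B(y,is)|.
\]
Keep $F\cap B(y,is)$, remove $B(y,(i+1)s)$ from $F$, and repeat until nothing is left. The kept pieces contain at least half of the points. They have diameter at most $2ms$ and are more than $s$ apart.
\end{proof}

\begin{lemma}\label{lem:shrink}
Every Borel set $U$ has a scattered Borel subset $T$ such that, for all $x\in X$ and all integers $0\le i<m$,
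\[
|(U\setminus T)\cap B(x,is)|\le\tfrac23\,|U\cap B(x,(i+1)s)|.
\]
\end{lemma}

\begin{proof}
Identify sets with $\{0,1\}$-valued profiles, and call a set admissible if it is a scattered subset of $U$. This condition has range $(2m+1)s$. Indeed, an $s$-chain from $x$ that leaves $B(x,2ms)$ can be stopped at its first exit. Charge cost $1$ for each point of $U$ that is left out, and $0$ otherwise. The empty set is admissible, so Theorem~\ref{thm:stable} provides an $(ms,\frac12)$-stable Borel set $T$. Gains are integers, so no move has positive gain.

Let $F:=U\cap B(x,is)$ and $F':=U\cap B(x,(i+1)s)$. Let $T_F\subseteq F$ be given by Lemma~\ref{lem:carve}. The set $(T\setminus F')\cup T_F$ is admissible, because its two parts are scattered and more than $s$ apart. It arises from $T$ by an $ms$-move at $x$. By stability,
\[
|F\setminus T|\le|F'\setminus T|\le|F'|-|F|/2.
\]
Also $|F\setminus T|\le|F|$. Adding two thirds of the first bound to one third of the second gives $|F\setminus T|\le\frac23|F'|$.
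\end{proof}

Put $U_0:=X$. For $1\le k\le m$, apply Lemma~\ref{lem:shrink} to $U_{k-1}$ to obtain $T_k$, and put $U_k:=U_{k-1}\setminus T_k$. By \eqref{eq:m}, for every $x$,
\[
|U_m\cap B(x,0)|\le\tfrac23|U_{m-1}\cap B(x,s)|\le\cdots\le(\tfrac23)^m|B(x,ms)|<1.
\]
Thus $U_m$ is empty, and $T_1,\ldots,T_m$ cover $X$. \qed

\section{Proof of Theorem~\ref{thm:thin}}\label{app:thin}

Put $q:=1/(1+\delta)$ and $\kappa:=\frac12+\delta$. For a bounded function $f\colon X\to[0,\infty)$ and an observer $x$, define the discounted sum
\[
\Phi_x(f):=\sum_{i\ge0}q^i\sum_{y\in B(x,is)}f(y).
\]
Note that $f(x)\le\Phi_x(f)$. We have $q\le e^{-\delta/2}$ and $\log V(is)\le H(\delta/(4s))+i\delta/4$. Therefore
\begin{equation}\label{eq:M}
\Phi_x(1)\le M:=\sum_{i\ge0}q^iV(is)\le\frac{e^{H(\delta/(4s))}}{1-e^{-\delta/4}}\le\frac8\delta\,e^{H(\delta/(4s))}.
\end{equation}

\subsection{A single wall}

\begin{lemma}\label{lem:one}
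Let $A$ be a $2s$-separator, let $w\colon X\to[0,\infty)$ be bounded and Borel, and let $\varepsilon>0$. There is an $s$-separator $\hat A$ extending $A$ such that
\[
\Phi_x(w\one_{Z(\hat A)})\le\kappa\,\Phi_x(w\one_{Z(A)})+\varepsilon\qquad\text{for every }x\in X.
\]
\end{lemma}

\begin{proof}
Choose $\eta>0$ and a positive integer $I$ such that
\begin{equation}\label{eq:err}
\frac\eta{1-q}+(\sup w)\sum_{i\ge I}q^iV(is)\le\varepsilon.
\end{equation}
Identify separators with profiles taking values in $\{+,-,0\}$, where $0$ marks the wall. Call a profile admissible if it is $+$ on $A^+$, is $-$ on $A^-$, and has no $+$ within distance $s$ of a $-$. Charge $w(y)$ for opinion $0$ at $y$, and nothing for the other opinions. The profile $A$ is admissible. Theorem~\ref{thm:stable} provides an $(Is,\eta)$-stable Borel profile $\hat A$.

For $k\in\{0,1\}$, consider the $s$-separator
\[
A^{(k)}:=\bigl(\{y:d(y,A^+)\le ks\},\ \{y:d(y,A^+)>(k+1)s\}\bigr).
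\]
Balls are finite, so $d(y,A^+)$ is attained whenever it is finite. In particular it exceeds $2s$ on $A^-$. Thus both $A^{(k)}$ extend $A$, and their walls are disjoint subsets of $Z(A)$.

Fix $x$. Let $F(i)$ and $\hat F(i)$ be the total weights of $Z(A)\cap B(x,is)$ and $Z(\hat A)\cap B(x,is)$, respectively. Given $0\le i<I$, choose $k$ such that $Z(A^{(k)})\cap B(x,is)$ has weight at most $F(i)/2$. Define a competing profile to be
\[
\begin{cases}
A^{(k)}&\text{on }B(x,is),\\
A&\text{on }B(x,(i+1)s)\setminus B(x,is),\\
\hat A&\text{outside }B(x,(i+1)s).
\end{cases}
\]
This profile extends $A$. On the first two regions its nonzero opinions agree with $A^{(k)}$, and on the last two they agree with $\hat A$. Points of the first and third regions are more than $s$ apart. The competitor is therefore admissible, and it arises from $\hat A$ by an $Is$-move at $x$. By stability,
\[
\hat F(i)\le\hat F(i+1)\le\tfrac12F(i)+\bigl(F(i+1)-F(i)\bigr)+\eta.
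\]
Multiply by $q^i$ and sum over $i<I$. For $i\ge I$ use $\hat F(i)\le(\sup w)V(is)$. Since $F(i+1)-\frac12F(i)\ge0$ for all $i$, \eqref{eq:err} yields
\begin{align*}
\sum_{i\ge0}q^i\hat F(i)&\le\sum_{i\ge0}q^i\bigl(F(i+1)-\tfrac12F(i)\bigr)+\varepsilon\\
&\le\Bigl(\frac1q-\frac12\Bigr)\sum_{i\ge0}q^iF(i)+\varepsilon.
\end{align*}
This is the claim, because $1/q-1/2=\kappa$.
\end{proof}

\subsection{A sequence of walls}

Let $w_0\equiv1$. On receiving $A_n$, apply Lemma~\ref{lem:one} with weight $w_{n-1}$ and $\varepsilon=2^{-n}$ to obtain $\hat A_n$. Then set
\[
u_n:=\delta\bigl(\one_{Z(\hat A_n)}-\kappa\one_{Z(A_n)}\bigr),\qquad w_n:=(1+u_n)\,w_{n-1}.
\]
Since $Z(\hat A_n)\subseteq Z(A_n)$, we have $|u_n|\le\delta\one_{Z(A_n)}$. Thus each $w_n$ is positive, bounded and Borel, and the recursion can continue. Property (i) holds by construction.

By Lemma~\ref{lem:one}, $\Phi_x(w_n)\le\Phi_x(w_{n-1})+2^{-n}$ for every $x$. Consequently,
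\[
w_N(x)\le\Phi_x(w_N)\le M+1.
\]
Let $a$ and $b$ be the numbers of indices $n\le N$ with $x\in Z(\hat A_n)$ and $x\in Z(A_n)$, respectively. The inequality $\log(1+u)\ge u-u^2$, valid for $|u|\le\frac12$, gives
\[
\log(M+1)\ge\log w_N(x)\ge\delta a-\delta\kappa b-\delta^2b.
\]
Hence $a\le(\frac12+2\delta)b+\delta^{-1}\log(M+1)$. By \eqref{eq:M}, $\delta^{-1}\log(M+1)\le Q(s,\delta)$, which proves (ii). \qed

\end{document}
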